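\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LR}{\mathcal{L}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\Gap}[2]{\mathsf{MaxCSP}(\F)[#1,#2]}

\title{Space Lower Bounds for Streaming CSPs:\\ From Square Root to Near-Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

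\begin{abstract}
We study $p$-pass, $S$-space streaming algorithms that approximate the value of a constraint satisfaction problem (CSP) on $N$ variables. Fei, Minzer and Wang proved that every integrality gap of the basic linear program forces $pS=\Omega(\sqrt N)$, and that two-wise independent predicates force $pS=\Omega(N)$. We prove a lower bound that covers the range between these two cases.
\begin{enumerate}
\item For every CSP, a gap instance with branching number $D$ whose local distributions have pairwise correlation at most $\theta$ forces $pS\ge N^{\gamma-o(1)}$. Here $\gamma=1$ if $\theta^4D\le1$, and $\gamma=\ln D/(2\ln(\theta^2D))$ otherwise.
\item Distinguishing Max-Cut value $1/2+\varepsilon$ from $1/2+O(\varepsilon^2)$ requires $pS\ge N^{1-o(1)}$, although semidefinite programming solves this problem in polynomial time.
\end{enumerate}
The proof is a query-to-communication lifting argument for random lifts over a quasirandom group of constant size. It loses nothing in the exponent and remains valid far above the birthday bound.
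\end{abstract}

\section{Introduction}

The approximability of CSPs by single-pass streaming algorithms of sublinear space is now well understood, with the basic linear program marking the threshold \cite{KK19,FMW26,STV26,ABF26}. The same threshold governs multi-pass algorithms of polylogarithmic space \cite{FMW25}. Much less is known when both the space and the number of passes may grow. With $O(\log N)$ passes and $\widetilde O(\sqrt N)$ space one can already test bipartiteness \cite{FR26}, which the linear program cannot do. This paper concerns the limits of such algorithms when their space lies between $\sqrt N$ and $N$.

\subsection{CSPs in the Streaming Model}

Fix a finite alphabet $\Sigma$, an arity $k\ge2$, and a family $\F$ of predicates $\Sigma^k\to\{0,1\}$. An instance $\I$ is a list of constraints, each applying a predicate of $\F$ to $k$ distinct variables. Its value $\val_\I$ is the largest fraction of constraints that an assignment satisfies. In the problem $\Gap cs$, a randomized algorithm reads the list $p$ times in a fixed order using $S$ bits of memory. It must distinguish $\val_\I\ge c$ from $\val_\I\le s$ with success probability $2/3$.

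A solution of the basic LP assigns a distribution $\pi_u$ on $\Sigma$ to each variable $u$, and a distribution $\mu_C$ on $\Sigma^k$ to each constraint $C$. The marginals of $\mu_C$ must be the distributions of the variables of $C$. The value of the solution is the average over $C$ of the probability that a sample from $\mu_C$ satisfies $C$.

Fei, Minzer and Wang \cite{FMW26} proved three lower bounds. An LP integrality gap gives $S=\Omega(\sqrt N/p)$, and it also gives $S\ge N2^{-O(p)}$. Predicates that support two-wise independence give $S=\Omega(N/p)$, a bound that passes through gadget reductions to all CSPs of unbounded width. They asked which criteria separate the tradeoff $\sqrt N$ from the tradeoff $N$, and whether anything lies in between.

\subsection{Main Results}

Our bound depends on how strongly the LP solution correlates pairs of variables. The \emph{maximal correlation} of random variables $A,B$ is the supremum of $\E[f(A)g(B)]$ over functions with mean zero and variance at most one.

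\begin{definition}
For $\theta\in[0,1]$, let $\val^\theta_\I$ be the best value of an LP solution in which every two coordinates of every $\mu_C$ have maximal correlation at most $\theta$. If $\I$ has $n_0$ variables and $m_0$ constraints, put $\dev_\I=k\sqrt{(n_0/m_0)\ln|\Sigma|}$.
\end{definition}

Thus $\val^1_\I$ is the LP value, and $\val^0_\I$ is the value of the best pairwise independent solution. Repeating every constraint makes $\dev_\I$ as small as we like, at the price of a larger degree.

\begin{theorem}\label{thm:main}
Let $\I$ be an instance of maximum degree at most $d$, with $D=(d-1)(k-1)\ge2$. Let $\theta\in[0,1]$, and suppose that $\val_\I+3\,\dev_\I<s<c<\val^\theta_\I$. Then every $p$-pass, $S$-space algorithm for $\Gap cs$ on $N$ variables satisfies
\[
pS\ge N^{\gamma(\theta,D)-o(1)},\qquad\text{where}\quad
\gamma(\theta,D)=\begin{cases}1&\text{if }\theta^4D\le1,\\[1mm] \dfrac{\ln D}{2\ln(\theta^2D)}&\text{if }\theta^4D>1.\end{cases}
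\]
This holds even on inputs of maximum degree $d$.
\end{theorem}

The exponent moves continuously from $1/2$ at $\theta=1$ to $1$ at $\theta=D^{-1/4}$. The cases $\theta=1$ and $\theta=0$ recover the two $pS$ bounds of \cite{FMW26}, except that we lose a factor $N^{o(1)}$ and perfect completeness. Near-linear hardness needs much less than pairwise independence.

\begin{corollary}\label{cor:linear}
For every instance $\I$ there is a constant $C_\I$ such that, whenever $\theta>0$ and $\val_\I+C_\I\theta^2\le s<c<\val_\I^\theta$, the problem $\Gap cs$ requires $pS\ge N^{1-o(1)}$.
\end{corollary}
\begin{proof}
Let $d$ be the maximum degree of $\I$, and repeat each constraint $j=\lfloor\theta^{-4}/(dk)\rfloor$ times. The new instance has $D\le\theta^{-4}$ and deviation term $\dev_\I/\sqrt j=O(\theta^2)$. If $j<3$, a large $C_\I$ makes the statement vacuous.
\end{proof}

\subsubsection{Discussion: Max-Cut}

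\begin{corollary}\label{cor:maxcut}
For every fixed $0<\varepsilon<1/72$, the problem $\mathsf{MaxCut}[\frac12+\varepsilon,\frac12+72\varepsilon^2]$ requires $pS\ge N^{1-o(1)}$. For every $t\ge2$, $\delta>0$ and sufficiently small fixed $\varepsilon$, the problem $\mathsf{MaxCut}[\frac12+\varepsilon,\frac12+\varepsilon^t]$ requires $pS\ge N^{t/(2t-2)-\delta}$ for large $N$.
\end{corollary}
\begin{proof}
For $\I=K_{d+1}$ we have $\val_\I+3\,\dev_\I<\frac12+8/\sqrt d$ and $\val^\theta_\I\ge(1+\theta)/2$. Take $\theta=3\varepsilon$. Use $d=\lceil\theta^{-4}\rceil$ for the first statement and $d=\lceil64\varepsilon^{-2t}\rceil$ for the second.
\end{proof}

Given a graph of Max-Cut value $\frac12+\varepsilon$, the algorithm of Charikar and Wirth \cite{CW04} finds a cut of value $\frac12+\Omega(\varepsilon/\log(1/\varepsilon))$ in polynomial time. So algorithms with $N^{0.99}$ space and $N^{0.001}$ passes are strictly weaker for Max-Cut than semidefinite programming. For the same reason, Corollary~\ref{cor:maxcut} cannot come from a polynomial-time gadget reduction from an NP-hard gap problem, unless $\mathrm P=\mathrm{NP}$. To our knowledge, the best previous bound for these gaps was $\Omega(\sqrt N/p)$ once $p$ is a large multiple of $\log N$.

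\subsubsection{Discussion: Query Lower Bounds}

The closest earlier results above $\sqrt N$ are in the bounded-degree query model. Bogdanov, Obata and Trevisan \cite{BOT02} proved linear bounds for several NP-hard gaps. Yoshida \cite{Yos11} and Chiplunkar et al.\ \cite{CKK18} used noisy parities to show that approximating Max-Cut within a factor $2-\varepsilon$ takes $N^{1/2+\Omega(\varepsilon/\log(1/\varepsilon))}$ queries; see also \cite{WX26} on noise and the birthday scale. Our hard instances are also noisy planted instances. A streaming algorithm can simulate a query in one pass, and it can do much more, since it sees every constraint. Most of our work goes into showing that this extra power does not change the exponent that we prove.

\subsection{Technical Overview}

The following heuristic, which the proof does not use, explains the formula. In a random instance on $n$ variables, a ball with $q=D^h$ constraints contains about $q^2/n$ cycles of length $2h$. A planted assignment biases each of them by $\theta^{2h}$. The total $\chi^2$-signal is $(q^2/n)\theta^{4h}$, which reaches $1$ at $q=n^\gamma$ when $\theta^4D>1$.

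As in \cite{FMW26}, we split a protocol into a structured and a pseudorandom part. Above $\sqrt n$ the structured part contains polynomially many cycles. Their biases are small only after cancellation, so we cannot afford to add up their absolute values.

\paragraph{Two levels of randomness.} The input is a random hypergraph whose hyperedges carry labels from a fixed alternating group, and the stream is the corresponding lift. The two cases differ only in the labels. This lets us fix the hypergraph when we analyze the labels, and use its randomness separately when we count cycles.

\paragraph{From protocols to decision trees.} We mark the hyperedges about whose labels the transcript says a lot, and close this set under short connecting paths. Every remaining cycle then has a long unmarked stretch. Along that stretch, mixing in quasirandom groups \cite{Gow08,BNP08} hides the labels. Such mixing was used for communication lower bounds by Gowers and Viola \cite{GV15}. We also use the density-restoring partitions of \cite{GLM16,GPW17}, and we show that they rarely fix an unmarked label. As a result the protocol can be simulated by a decision tree on the labels.

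\paragraph{Bounding the decision tree.} A high-moment potential shows that adaptivity gains almost nothing over the second-moment bound, which is a weighted count of leafless subgraphs. To count them we decompose them into trails in the exploration forest. A step down the forest has many continuations, while a step up has one. Each trail can be traversed so that at most half of its steps go down. This replaces $D$ by $\sqrt D$, and it turns the Kesten--Stigum condition $\theta^2D\le1$ \cite{KS66} into $\theta^4D\le1$.

\subsection{Open Problems}

We prove only lower bounds, so our criterion for near-linear space is sufficient but not known to be necessary. Is there a sublinear-space algorithm for $\mathsf{MaxCut}[\frac12+\varepsilon,\frac12+\varepsilon^{t}]$ for every $t>2$ and small $\varepsilon$? Can the factor $N^{o(1)}$ be removed? Finally, does every query lower bound for CSPs lift to streaming with the same exponent? Our argument needs the no-distribution to be a product distribution.

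\section{Preliminaries}

\subsection{General Notations}

We call constraints \emph{hyperedges}. The \emph{factor graph} of an instance joins each hyperedge to its $k$ variables. The words \emph{node}, \emph{edge}, \emph{walk}, \emph{distance} and \emph{girth} always refer to it. A subgraph $H$ is a set of $|H|$ edges, and it is \emph{leafless} if no node has degree one in it. A connected $H$ is covered by a walk of length $2|H|$. For a set $Z$ of hyperedges, $V(Z)$ is the set of their variables.

Densities and norms are taken with respect to uniform measures. For a function $f$ on a product space, $\E_ef$ averages out the coordinate $e$, and $f_U$ averages out all coordinates outside $U$. The Efron--Stein decomposition is $f=\sum_Uf^{=U}$, where $f^{=U}=\sum_{T\subseteq U}(-1)^{|U\setminus T|}f_T$. The function $f^{=U}$ depends only on the coordinates in $U$ and has mean zero in each of them.

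\subsection{Three Inequalities}

\begin{proposition}[\cite{Wit75}]\label{prop:tensor}
If the pairs $(A_i,B_i)$ are independent and each has maximal correlation at most $\theta$, then so does the pair $((A_i)_i,(B_i)_i)$. Applying independent randomized maps to the two sides does not increase maximal correlation.
\end{proposition}

\begin{proposition}[\cite{Gow08,BNP08}]\label{prop:quasi}
Let $\Gamma=A_L$ be the alternating group, with $L\ge6$. If $F:\Gamma^U\to\mathbb R$ has mean zero in each coordinate, then $\E_z|\E_wF(wz)F(w)|\le(L-1)^{-|U|/2}\|F\|_2^2$.
\end{proposition}
\begin{proof}
The Fourier transform of $F$ is supported on representations $\varpi$ of dimension at least $(L-1)^{|U|}$. By Plancherel, the mean square of the inner expectation is at most $\sum_\varpi\dim(\varpi)\|\widehat F(\varpi)\|_{\mathrm{HS}}^4\le(L-1)^{-|U|}\|F\|_2^4$.
\end{proof}

\begin{proposition}\label{prop:hyper}
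Let $u$ be a vector in a Euclidean space, and let $\xi$ be a mean-zero random vector with $\|\xi\|\le b$. Then $\E\|u+\xi\|^{2h}\le(\|u\|^2+8hb^2)^h$ for every integer $h\ge1$.
\end{proposition}
\begin{proof}
By Jensen's inequality we may replace $\xi$ by $\pm(\xi-\xi')$, with an independent copy $\xi'$ and a random sign. For fixed $w$, the average of $\|u\pm w\|^{2h}$ is at most the average of $(\|u\|\pm\|w\|)^{2h}$. By the two-point hypercontractive inequality \cite[Chapter 9]{OD14}, this is at most $(\|u\|^2+(2h-1)\|w\|^2)^h$.
\end{proof}

\subsection{Random Lifts}

Suppose each constraint of an instance $\mathcal J$ is given a tuple $(y_1,\dots,y_k)$ of permutations of $[L]$. The associated \emph{$L$-lift} replaces each variable $u$ by the \emph{class} $\{u\}\times[L]$. It replaces a constraint on $(u_1,\dots,u_k)$ by $L$ constraints with the same predicate, on the tuples $((u_j,y_j(\omega)))_{j\in[k]}$ for $\omega\in[L]$.

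\begin{lemma}\label{lem:lift}
Let $\mathcal J$ have $n_0$ variables and maximum degree at most $d$, and let $L\ge3d$. If the permutations are independent and uniform in $S_L$, or in $A_L$, then the lift has value at most $\val_{\mathcal J}+\dev_{\mathcal J}$, except with probability $|\Sigma|^{-n_0L/2}$.
\end{lemma}
\begin{proof}
Let $m_0$ be the number of constraints, and consider $S_L$ first, where we may take $y_1=\mathrm{id}$. A fixed assignment has expected value at most $\val_{\mathcal J}$, by independent rounding. Reveal the $m_0L$ lifted constraints one at a time. Two outcomes of a step can be coupled so that the lifts differ in at most $k$ constraints. By the Azuma--Hoeffding inequality, an upward deviation of $\dev_{\mathcal J}$ has probability at most $\exp(-2m_0L\,\dev_{\mathcal J}^2/k^2)=|\Sigma|^{-2n_0L}$. Conditioning all permutations to be even costs a factor $2^{km_0}\le|\Sigma|^{n_0L/2}$. Now take a union bound over assignments.
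\end{proof}

\section{Streaming Lower Bound from Communication Complexity}

\subsection{Parameters}

We may assume $D^{-1/4}\le\theta<1$. A smaller $\theta$ can be raised to $D^{-1/4}$ without changing $\gamma$. If $\theta=1$, we mix each $\mu_C$ slightly with the product of its marginals, which lowers $\theta$ and keeps the value above $c$.

Fix $0<a<\gamma(\theta,D)$ and put $\Delta=\max\{d,k\}$. Choose constants $\theta<\theta_1<\theta_2<\theta_3<\vartheta<1$ such that
\[
\lambda:=\frac{4\ln(1/\vartheta)}{\ln D}\in(0,1)\qquad\text{satisfies}\qquad a(2-\lambda)<1.
\]
For a small constant $\beta>0$ and $n\to\infty$, set
\begin{equation}\label{eq:params}
q=n^{a+3\beta},\qquad \ell=\Big\lfloor\frac{\beta\ln n}{4\ln(2\Delta)}\Big\rfloor,\qquad\text{where $\beta$ is so small that}\quad q\le q^{2-\lambda}\le n^{1-2\beta}.
\end{equation}
Fix a noise rate $\eta>0$ with $c+2\eta<\val^\theta_\I$. Finally, choose a large constant $\Lambda$, and then a much larger constant $L$. Put $\Gamma=A_L$. Implied constants may depend on all of these choices.

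\subsection{The Pattern and the Planted Labels}

Take a random $\lceil n^\beta\rceil$-lift of $\I$. The expected number of its cycles of length at most $\ell$ is $O((2\Delta)^\ell)=O(n^{\beta/4})$. Fix a lift that has at most $n^{\beta/2}$ such cycles and satisfies Lemma~\ref{lem:lift}, and delete one constraint from each of these cycles. We call the result the \emph{pattern}. It has $K=O(n^\beta)$ constraints, girth greater than $\ell$, and value at most $\val_\I+\dev_\I+o(1)$. It inherits from $\I$ an LP solution with correlations at most $\theta$ and value $\val^\theta_\I-o(1)$.

For each variable $u$, let $\phi_u:[L]\to\Sigma$ be the quantile map of $\pi_u$ for a fixed order on $\Sigma$.

\begin{lemma}\label{lem:planted}
For each constraint $C$ on $(u_1,\dots,u_k)$ there is a density $\psi_C$ on $\Gamma^k$ such that $\sigma\sim\psi_C$ has the following properties.
\begin{enumerate}
\item Its law is invariant under multiplying all $\sigma_j$ on the right by a common element.
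\item Each $\sigma_j$ is uniform, and any two have maximal correlation at most $\theta$.
\item For uniform $\omega\in[L]$, the law of $(\phi_{u_j}(\sigma_j(\omega)))_j$ tends to $\mu_C$ as $L\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $L$ independent rows from $\mu_C$. Let $\sigma_j(\omega)$ be the rank of row $\omega$ when the rows are sorted by their $j$-th entry, with ties broken randomly and independently for each $j$. If $\sigma_j$ is odd, multiply it on the left by $(1\,2)$. Exchangeability of the rows gives the first property, and hence uniformity. Proposition~\ref{prop:tensor} bounds the correlations. The third property is the law of large numbers.
\end{proof}

\subsection{The Communication Game}

There is one player for each constraint $i$ of the pattern. She receives an independent uniformly random perfect $k$-partite matching $M_i$ on the $k$ classes, each of size $n$, that lift the variables of her constraint. Together the matchings $M=(M_i)_i$ form an $n$-lift $G$ of the pattern, with variable set $V$ and hyperedge set $E$. The factor graph of $G$ has girth greater than $\ell$. Moreover,
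\begin{equation}\label{eq:distinct}
\text{distinct hyperedges at distance at most $\ell$ belong to distinct players,}
\end{equation}
since otherwise a path between them would yield a short cycle in the pattern.

Each hyperedge $e=(v_1,\dots,v_k)$ has a label $y_e\in\Gamma^k$, given to its owner. We view $y_{e,j}$ as sitting on the edge $(e,v_j)$.
\begin{itemize}
\item In the \emph{no case}, the labels are independent and uniform.
\item In the \emph{yes case}, draw $x\in\Gamma^V$ uniformly. Set $y_e=(x_{v_1}\sigma_1,\dots,x_{v_k}\sigma_k)$ with independent $\sigma\sim\psi_e$, where $\psi_e$ is the density for the constraint below $e$.
\end{itemize}
Before the game starts, each player replaces each of her labels, independently with probability $\eta$, by a uniform one. The players then broadcast messages in a fixed order. Each message is a function of the earlier messages, the speaker's matching, and her noisy labels. We write $\tau_t$ for the first $t$ messages. The symbol $y$ always denotes the labels before the noise.

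\begin{theorem}\label{thm:comm}
Suppose $pS\le n^a$. For every protocol with $r=pK$ messages of $S\ge1$ bits each, the laws of $\tau_r$ in the two cases have total variation distance $o(1)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:comm}]
The stream is the $L$-lift of $G$ defined by the noisy labels, listed player by player. It has maximum degree at most $d$ and $N=O(n^{1+\beta})$ variables.

In the no case, two more applications of Lemma~\ref{lem:lift} show that its value is at most $\val_\I+3\,\dev_\I+o(1)<s$ with probability $1-o(1)$. In the yes case, give $(v,\omega)$ the value $\phi_u(x_v^{-1}(\omega))$, where $v$ lies above $u$. For large $L$, Lemma~\ref{lem:planted} and Hoeffding's inequality show that this assignment has value at least $\val^\theta_\I-2\eta>c$ with probability $1-o(1)$.

Fix the random bits of the algorithm by averaging. Broadcasting its memory after each player's block gives a protocol with advantage $1/3-o(1)$. Hence $pS>n^a=\Omega(N^{a/(1+\beta)})$. Other values of $N$ are covered by padding. Let $a\to\gamma$ and $\beta\to0$.
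\end{proof}

\section{The Communication Lower Bound}

Fix a protocol as in Theorem~\ref{thm:comm}. Given $M$, the density of the labels in the yes case is $\LR=\LR_E$, where
\[
\LR_X(y)=\E_x\prod_{e\in X}\psi_e^y(x),\qquad \psi^y_e(x)=\psi_e(x_{v_1}^{-1}y_{e,1},\dots,x_{v_k}^{-1}y_{e,k}).
\]
For uniform $y$ we have $\LR_X=\E[\LR\mid y_X]$. A \emph{gauge} $g\in\Gamma^{V\cup E}$ acts on labels by $(g\cdot y)_{e,j}=g_{v_j}y_{e,j}g_e^{-1}$. Both label distributions are gauge invariant.

\subsection{Heavy Hyperedges}

Given $M$ and $y$, the probability of $\tau_t$ is $\prod_iF_i(y)$. Here $F_i$ is the probability, over her noise, that player $i$'s input is consistent with her messages. In the no case, the labels given $(M,\tau_t)$ therefore have density $f=\prod_if_i$, where $f_i=F_i/\E F_i$. The function $f_i$ is determined by $(M_i,\tau_t)$ and changes only when player $i$ speaks.

\begin{definition}
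A hyperedge $e\in M_i$ is \emph{heavy} at time $t$ if $\Prb_{y\sim f_i}[f_i(y)>2\,\E_ef_i(y)]>1/\Lambda$.
\end{definition}

\begin{lemma}\label{lem:heavy}
In the no case, the expected number of hyperedges that are ever heavy is $O(rS)$.
\end{lemma}
\begin{proof}
Fix $M$, and let $b_e$ indicate that the label of $e$ is replaced by noise. Its posterior probability given $(y,\tau_t)$ is $\kappa_{e,t}=\eta\,\E_ef_i(y)/f_i(y)$, a martingale in $t$. By convexity, $\E[\mathrm{KL}(\kappa_{e,t}\|\eta)\mid\tau_t]$ is a submartingale, with final expectation $I(b_e;\tau_r\mid y)$. Since $\mathrm{KL}(\kappa\|\eta)\ge\eta/8$ for $\kappa\le\eta/2$, it is at least $\eta/(8\Lambda)$ whenever $e$ is heavy. By Doob's inequality, $e$ is ever heavy with probability at most $(8\Lambda/\eta)I(b_e;\tau_r\mid y)$. The bits $b_e$ are independent given $y$, so these informations sum to at most $rS$.
\end{proof}

\subsection{The Exploration}

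For the analysis we let the players make extra announcements about their matchings. These define a growing set $X\subseteq E$ of \emph{exposed} hyperedges and a subset $Z\subseteq X$. The \emph{history} consists of all messages and announcements so far. Each of them depends only on the earlier history and on one player's data. So in the no case the players remain independent given the history. Let $\nu_i$ be the conditional law of $M_i$ in the no case.

Put $\rho=e^{2k}/n^{k-1}$. We call $\nu_i$ \emph{spread} if $\nu_i[U\subseteq M_i]\le\rho^{|U|}$ for every set $U$ of unexposed potential hyperedges. This holds initially, because $n!/(n-j)!\ge(n/e)^j$.

A \emph{turn} of player $i$ has three steps. A variable is \emph{old} if it lies in a hyperedge exposed before the turn.
\begin{enumerate}
\item She exposes all her unexposed hyperedges with at least two old variables. These are called \emph{collisions}.
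\item She performs one task. Either she sends the next message and exposes her heavy hyperedges, or she exposes her hyperedge at a requested variable.
\item While $\nu_i$ is not spread, she takes the first inclusion-maximal violating set $U$ and announces whether $U\subseteq M_i$. If so, $U$ is exposed and the turn ends.
\end{enumerate}
By maximality, $\nu_i$ is spread at the end of the turn. The hyperedges exposed in one turn are disjoint, and those that are not collisions have at most one old variable.

A \emph{chord} of $Z$ is a path of length at most $\ell$ that joins two distinct variables of $V(Z)$ and uses no hyperedge of $Z$. In round $t$, the speaker takes a turn to send her message, and her heavy hyperedges are added to $Z$. We then repeat two actions until $Z$ has no chord:
\begin{itemize}
\item expose all hyperedges within distance $\ell$ of $V(Z)$, using one request for each missing hyperedge;
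\item if there is a chord, add its hyperedges to $Z$.
\end{itemize}
Let $Z_t$ be the set $Z$ after round $t$, with $Z_0=\emptyset$. The exploration up to round $t$ is a deterministic function of $(M,\tau_t)$.

\begin{definition}
The final set $X$ is \emph{tame} if $|X|\le q$, each leafless subgraph $H$ of its factor graph contains at most $|H|/(\ln n)^{1/3}$ collisions, and $\sum_H\theta_2^{|H|}\le n^{-\beta/4}$, where the sum is over nonempty leafless subgraphs.
\end{definition}

\subsection{Three Main Lemmas}

\begin{lemma}[Junta lemma]\label{lem:junta}
Fix $M$ and a possible transcript $\tau_t$ with $t\ge1$, and let $\bar f(y)=\E_gf(g\cdot y)$. There is a function $\varphi$ of the labels on $Z_{t-1}$ such that $0\le\varphi\le\bar f$ and $\E\varphi\ge1-n^{-5}$.
\end{lemma}

\begin{lemma}[Exploration lemma]\label{lem:explore}
In the no case, $X$ is tame with probability $1-o(1)$.
\end{lemma}

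\begin{lemma}[Likelihood lemma]\label{lem:likelihood}
Fix $M$ and let $y$ be uniform. Suppose the messages are generated by a randomized rule that reads only the labels of hyperedges already exposed. Then $\E[\mathbf 1\{X\text{ is tame}\}\,|\LR_X-1|]=o(1)$, uniformly in $M$.
\end{lemma}

These are proved in Sections~\ref{sec:junta}, \ref{sec:explore} and~\ref{sec:likelihood}.

\subsection{Deducing the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Fix $M$. Apply a uniformly random gauge to $y$ before giving it to the players. This changes neither transcript distribution. The joint density of $(y,\tau_t)$ is now $P_t=\Prb_\no[\tau_t]\,\bar f_{\tau_t}(y)$ in the no case, and $P_t\LR$ in the yes case.

Define a \emph{simulator} that draws $y$ uniformly and generates the $t$-th message with probability
\[
\E[P_t\mid y_{Z_{t-1}}]\big/\E[P_{t-1}\mid y_{Z_{t-1}}].
\]
If the denominator vanishes, it chooses any possible message. By Lemma~\ref{lem:junta}, both $P_t$ and $P_{t-1}$ are within $2n^{-5}$ in $L^1$ of the conditional expectations above. By induction on $t$, the simulator's joint density is within $4rn^{-5}=o(1)$ of $P_r$. Hence Lemma~\ref{lem:explore} holds for the simulator as well. The simulator reads only exposed labels, so Lemma~\ref{lem:likelihood} gives $\E(1-\LR_X)^+=o(1)$, on average over $M$. As $(1-\LR_X)^+\le1$, the same holds under $P_r$.

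Let $\varphi_\tau$ be the function from Lemma~\ref{lem:junta} for a full transcript $\tau$. It depends only on $y_X$, so
\[
\Prb_\yes[\tau]\ge\Prb_\no[\tau]\,\E[\varphi_\tau\LR]=\Prb_\no[\tau]\,\E[\varphi_\tau\LR_X].
\]
Therefore $\sum_\tau(\Prb_\no[\tau]-\Prb_\yes[\tau])^+\le n^{-5}+\E_{P_r}(1-\LR_X)^+$. Average over $M$.
\end{proof}

\section{The Junta Lemma}\label{sec:junta}

Write $Z=Z_{t-1}$. This set has no chord, and it contains the heavy hyperedges of every player except possibly the speaker of round $t$. Put $\zeta=1/(8\Delta^3)$.

\subsection{Decomposition into Sparse Pieces}

For each player $i$ and each value of her labels on $Z$, partition the support of $f_i$ as follows. Let $u$ be the part of $f_i$ that remains, viewed as a function of her other labels. Choose a set $U$ of hyperedges and a value $\alpha$ that maximize $\Lambda^{-|U|}u_U(\alpha)$. Remove the piece $u\cdot\mathbf 1\{y_U=\alpha\}$, say that it \emph{pins} $U$, and repeat.

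Multiplying over the players writes $f$ as a sum of pieces of the form
\begin{equation}\label{eq:piece}
w\cdot\mathbf 1\{y_{Z\cup P}=\alpha\}\prod_iu_i.
\end{equation}
Here $w>0$, the set $P$ consists of the pinned hyperedges, and $u_i$ is a probability density on the labels of $M_i\setminus(Z\cup P)$. By maximality, the marginal of $u_i$ on any $j$ hyperedges is at most $\Lambda^j$. Choosing a piece with probability equal to its mass makes the sets $P\cap M_i$ independent.

\begin{lemma}\label{lem:pin}
If $e\notin Z$ does not belong to the speaker, then $\Prb[e\in P]\le10/\Lambda$.
\end{lemma}
\begin{proof}
Consider a piece that pins $U\ni e$, and let $u$ be the remainder just before its removal. Maximality gives $u_U(\alpha)\ge\Lambda u_{U\setminus\{e\}}(\alpha)$. The quantity $u_{U\setminus\{e\}}(\alpha)$ is the average of $\E_eu$ over $\{y_U=\alpha\}$. So at least half of the mass of the piece lies on points with $\E_eu\le(2/\Lambda)f_i$.

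Such a point satisfies $f_i>2\,\E_ef_i$ or $\E_eu\le(4/\Lambda)\E_ef_i$. Points of the first kind have total mass at most $1/\Lambda$, because $e$ is not heavy. A point of the second kind is removed when at most a $4/\Lambda$ fraction of the mass of its line in direction $e$ remains. These points therefore have total mass at most $4/\Lambda$.
\end{proof}

Call a piece \emph{sparse} if every walk of length $\ell$ visits at most $\zeta\ell$ distinct pinned hyperedges. There are at most $n^2\Delta^\ell$ such walks. By \eqref{eq:distinct} and Lemma~\ref{lem:pin}, each violates the condition with probability at most $2^\ell(10/\Lambda)^{\zeta\ell-1}$. Since $\ell=\Theta(\log n)$, for large $\Lambda$ the sparse pieces have total mass at least $1-n^{-6}$.

\subsection{Mixing of a Sparse Piece}

Fix a sparse piece \eqref{eq:piece} and any labels $y$. Condition on the gauge at the hyperedges of $Z$ and the variables of $V(Z)$.

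Form a graph $G'$ from the factor graph by deleting the hyperedges of $Z$ and splitting each variable of $V(Z)$ into leaves, one for each remaining edge. Call these leaves \emph{terminals}. The girth exceeds $\ell$ and $Z$ has no chord, so
\begin{equation}\label{eq:tree}
\text{a connected subgraph of $G'$ with at most $\ell$ edges is a tree with at most one terminal.}
\end{equation}
A \emph{block} is a connected component of the set of edges at pinned hyperedges. A block with $\ell/2$ or more edges would contain a walk of length $\ell$ through at least $\lfloor\ell/2\rfloor/k$ pinned hyperedges, contradicting sparsity. So every block is a tree with at most one terminal.

It follows that the event $(g\cdot y)_P=\alpha_P$ has probability exactly $|\Gamma|^{-k|P|}$. Condition on it too. Now the gauge on a block with a terminal is fixed, and the gauge on any other block is determined by one uniform element. Nodes that are neither terminals nor in blocks are \emph{free}. Their gauges are uniform. All these uniform elements are independent.

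\begin{lemma}\label{lem:mix}
Under this conditioning, $|\E_g\prod_iu_i(g\cdot y)-1|\le n^{-6}$.
\end{lemma}
\begin{proof}
Expand each $u_i$ in the Efron--Stein decomposition whose coordinates are edges. The expectation becomes $\sum_HT_H$, where $H$ ranges over sets of edges of $G'$ outside the blocks, $H_i$ is the part owned by player $i$, and
\[
T_H=\E_g\prod_iu_i^{=H_i}(g\cdot y).
\]
We have $T_\emptyset=1$ and $\|u_i^{=H_i}\|_\infty\le(2\Lambda)^{|H_i|}$. Let $\widehat H$ be the union of $H$ and the blocks that it touches. Note that $\widehat H$ determines $H$.

\paragraph{Step 1: small components vanish.} Suppose a component of $\widehat H$ has at most $\ell$ edges. Contract its blocks. By \eqref{eq:tree}, the result is a tree with a leaf that contains no terminal. Averaging over the gauge of that leaf randomizes exactly one coordinate of $H$, so $T_H=0$. From now on, every component has more than $\ell$ edges.

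\paragraph{Step 2: finding free hyperedges.} Call a hyperedge of $H$ \emph{clean} if all its neighbors in $H$ are free. A component with $h$ edges is covered by $3h/\ell$ walks of length at most $\ell$. It thus contains at most $(3h/\ell)(\zeta\ell+1)\le4\zeta h$ pinned hyperedges and terminals. Each of these accounts for at most $\Delta^3$ edges that are not at a clean hyperedge. So there are at least $|\widehat H|/(2k)$ clean hyperedges.

Color the players with $2\Delta^4$ colors so that players of equal color are at distance more than $4$ in the pattern. Some color class $J$ owns a set $E'$ of at least $|\widehat H|/(4k\Delta^4)$ clean hyperedges.

\paragraph{Step 3: mixing.} Condition on all gauges except those at $E'$ and at the neighbors of $E'$ in $H$. Players in $J$ share no class of variables. Any other player shares at most one class with the players in $J$. So the conditional expectation factors over $i\in J$, up to factors that are constant.

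Fix $i\in J$, let $E'_i=E'\cap M_i$, and let $U_j\subseteq E_i'$ consist of the hyperedges whose $j$-th edge is in $H$. The factor of $i$ has the form
\[
\E_{z,x_1,\dots,x_k}\Big[u\big((x_jy_jz^{-1})_{j}\big)\prod_{j=1}^kF_j(x_j)\Big]=\E_{w_1,\dots,w_k}[u(w)\,\Xi(w)],\qquad\Xi(w)=\E_z\prod_{j=1}^kF_j(w_jzy_j^{-1}).
\]
Here $z\in\Gamma^{E'_i}$ and $x_j,y_j,w_j\in\Gamma^{U_j}$, with $z$ restricted to $U_j$ in each product. The function $u$ is a restriction of $u_i^{=H_i}$, and $F_j$ is the product of the functions of the other players that involve $x_j$.

Since $u$ has mean zero in each coordinate, we may replace $F_j$ by $F_j^{=U_j}$. Write $\widetilde F_j(w)=F_j^{=U_j}(wy_j^{-1})$. Then
\[
\|\Xi\|_2^2=\E_z\prod_j\E_w[\widetilde F_j(wz)\widetilde F_j(w)]\le(L-1)^{-|E_i'|/(2k)}\prod_j\|F_j\|_\infty^2.
\]
For the inequality, apply Proposition~\ref{prop:quasi} to an index with $|U_j|\ge|E'_i|/k$, and Cauchy--Schwarz to the other indices. One more application of Cauchy--Schwarz bounds the factor of $i$. Multiplying over $i\in J$ gives
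\[
|T_H|\le\big(2\Lambda(L-1)^{-1/(16\Delta^6)}\big)^{|\widehat H|}.
\]

\paragraph{Step 4: summation.} There are at most $n^2\Delta^{2h}$ connected subgraphs with $h$ edges. Therefore
\[
\sum_{H\ne\emptyset}|T_H|\le\exp\Big(n^2\sum_{h>\ell}\big(2\Lambda\Delta^2(L-1)^{-1/(16\Delta^6)}\big)^h\Big)-1,
\]
which is at most $n^{-6}$ when $L$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:junta}]
Define
\[
\varphi(y)=(1-n^{-6})\sum_{\text{sparse pieces}}w\,|\Gamma|^{-k|P|}\,\Prb_g[(g\cdot y)_Z=\alpha_Z].
\]
Lemma~\ref{lem:mix} gives $\varphi\le\bar f$. The mean of each summand is the mass of its piece, so $\E\varphi\ge(1-n^{-6})^2$.
\end{proof}

\section{The Exploration Lemma}\label{sec:explore}

Throughout this section we work in the no case. We stop the exploration as soon as a step leaves more than $q$ hyperedges exposed.

A pair of variables from two different classes of player $i$ is \emph{tested} in her first turn in which both are old. As the pattern has girth more than $4$, each pair is tested at most once. Every pair of old variables in a collision is tested in the turn of that collision. By spreadness, given the history before a turn,
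\begin{equation}\label{eq:pairs}
\Prb[\text{$m$ specified tested pairs lie in $m$ distinct collisions}]\le(\rho n^{k-2})^m=(e^{2k}/n)^m.
\end{equation}

We organize the factor graph of $X$ as a rooted forest with extra edges. A new hyperedge becomes a child of one of its old variables, or a root if it has none. Its new variables become its children. The edges to its remaining old variables are \emph{cross edges}, and the endpoints of cross edges are \emph{marked}. Cross edges arise only from collisions, and every collision is marked. We write $c(H)$ for the number of cross edges in $H$.

\subsection{Few Hyperedges Are Exposed}

\begin{lemma}\label{lem:size}
With probability $1-o(1)$, the exploration ends with $|X|\le q$.
\end{lemma}
\begin{proof}
Let $A$ be the number of hyperedges that are ever heavy, and let $B$ be the number of collisions. At most $k^2q|X|$ pairs are tested, so \eqref{eq:pairs} gives $\E B=O(q/n)\,\E|X|$.

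Consider the number of edges minus the number of nodes in the factor graph of $Z$. It drops by at most one for each heavy hyperedge and rises by at least one for each chord. It never exceeds the number of cross edges, which is at most $kB$. So at most $A+kB$ chords are added, and $|Z|\le\ell(A+kB)$. Since $\Delta^\ell\le n^{\beta/4}$, there are at most $n^{\beta/2}(A+B)$ requests.

It remains to count the hyperedges exposed in step 3. Let $\Omega_i$ be the set of perfect matchings that contain the exposed hyperedges of player $i$. The potential $\sum_i\ln(|\Omega_i|\max\nu_i)$ is nonnegative and starts at zero. Conditioning on an outcome of probability $\pi$ raises it by at most $\ln(1/\pi)$. Thus a message raises it by at most $S$ in expectation. Announcing a random set $U$ of hyperedges in step 1 or 2 raises it in expectation by at most the entropy of $U$, which is at most $1+(1+k\ln n)\E|U|$.

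In step 3, suppose the process ends at a stage that is reached with probability $\pi$, and exposes a possibly empty set $U$. This outcome has probability at least $\pi\rho^{|U|}$. Before the step at most $q\le n/2$ hyperedges are exposed, so $|\Omega_i|$ shrinks by a factor of at least $(n/2e)^{(k-1)|U|}$. The potential thus changes by at most $\ln(1/\pi)-|U|$. Also $\E\ln(1/\pi)\le\int_0^1\ln(1/x)\,dx=1$.

Summing over all turns and using Lemma~\ref{lem:heavy}, we obtain $\E|X|\le n^\beta(rS+\E B)$ for large $n$. By \eqref{eq:params}, the second term is at most $\frac12\E|X|$. Hence $\E|X|=O(n^{a+2\beta})=o(q)$.
\end{proof}

\subsection{Collisions Are Scattered}

Put $R=\lceil\sqrt{\ln n}\rceil$. A node has at most $O(\min\{D^{j/2},q\})$ descendants at depth $j$. Since $D^{\lambda j/2}=\vartheta^{-2j}$, this number is
\begin{equation}\label{eq:desc}
O(q^{1-\lambda}\vartheta^{-2j}).
\end{equation}

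\begin{lemma}\label{lem:scatter}
With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item Every connected subgraph $H$ contains $O(1+|H|/R)$ marked nodes.
\item Every node has at most $(\ln n)^3\vartheta^{-2j}$ marked descendants at depth $j$, for every $j\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each collision a \emph{rank}. It is one more than the largest rank of an earlier collision within distance $3R$ of one of its old variables, and it is one if there is no such collision. Distances here are measured in the graph exposed before the turn. Let $B_j$ count the collisions of rank at least $j$. By \eqref{eq:pairs},
\[
\E B_{j+1}\le O(\Delta^{3R}q/n)\,\E B_j\le n^{-\beta}\,\E B_j.
\]
As $B_1\le n^2$, all ranks are at most $1+3/\beta$ with probability $1-o(1)$.

A connected subgraph with at most $3R$ edges is a tree, and by \eqref{eq:distinct} its hyperedges come from distinct turns. Let $e$ be its last collision and let $e'$ be another one. The last hyperedge on the path from $e'$ to $e$ must be $e$, since a last hyperedge in the interior would be a later collision. So $e$ has larger rank than $e'$. Deleting $e$ leaves at most $k$ subtrees. By induction on the rank, the tree contains $O(1)$ collisions. Each marked variable is adjacent to a collision, so a walk of length $R$ visits $O(1)$ marked nodes. Covering $H$ by such walks proves the first claim.

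For the second claim, fix a potential node $w$ and a depth $j$. Let $Y$ count the collisions with an old variable at depth $j$ below $w$. In each turn these come from a set $\mathcal C$ of potential hyperedges that is determined by the history. Spreadness gives
\[
\E\,2^{|\mathcal C\cap M_i|}=\sum_{U\subseteq\mathcal C}\nu_i[U\subseteq M_i]\le e^{\rho|\mathcal C|}.
\]
Each pair is tested once. So by \eqref{eq:desc} and \eqref{eq:params}, the sum of $\rho|\mathcal C|$ over all turns is $O(q^{2-\lambda}\vartheta^{-2j}/n)\le\vartheta^{-2j}$. Hence $Y\le2\vartheta^{-2j}+\ln^2n$, except with probability $2^{-\ln^2n}$. Take a union bound over the polynomially many pairs $(w,j)$. A marked node is either an old variable of a collision or a collision whose parent is such a variable, and the claim follows.
\end{proof}

If these two properties hold at some time, they hold at all earlier times. The first one shows that every connected subgraph satisfies
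\begin{equation}\label{eq:absorb}
(\ln n)^{O(c(H))}\le(\ln n)^{O(1)}(1+o(1))^{|H|}.
\end{equation}
Every component of a leafless subgraph has more than $\ell\ge R$ edges. So a leafless $H$ has $O(|H|/R)$ marked nodes, and it satisfies \eqref{eq:absorb} without the factor $(\ln n)^{O(1)}$.

\subsection{Counting Trails and Cycles}

A \emph{trail} is a directed walk with no repeated edge. Each of its steps goes up the forest, down the forest, or across a cross edge. Call it \emph{light} if it has no more down steps than up steps. Every trail is light in at least one of its two directions.

\begin{lemma}\label{lem:trails}
Suppose $|X|\le q$ and the properties of Lemma~\ref{lem:scatter} hold. For each fixed $t<\vartheta$ and each node $w$, the sum of $t^{|W|}(\ln n)^{-4c(W)}$ over light trails $W$ starting at $w$ is $O(q^{1-\lambda})$. The sum over those that do not end with a down step is $O(1)$.
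\end{lemma}
\begin{proof}
In a trail, an up step never follows a down step. So a trail with $c$ cross edges consists of $c+1$ segments, where segment $i$ goes up $u_i$ steps and then down $d_i$ steps. Fix these numbers. An up step has one choice, and a cross step has at most $\Delta$. Each segment except the last ends at a marked node, leaving at most $(\ln n)^3\vartheta^{-2d_i}$ choices. The last segment has one choice if it has no down step, and otherwise is bounded by \eqref{eq:desc}.

For a light trail, $\prod_i\vartheta^{-2d_i}\le\vartheta^{-\sum_i(u_i+d_i)}$. The second sum is therefore at most $\sum_c(\Delta/\ln n)^c(1-t/\vartheta)^{-2(c+1)}=O(1)$. The first sum has an extra factor $O(q^{1-\lambda})$.
\end{proof}

\begin{lemma}\label{lem:cycles}
For each fixed $t<\vartheta$, with probability $1-o(1)$ the cycles $Q$ of the exposed graph satisfy $\sum_Qt^{|Q|}\le n^{-\beta/2}$.
\end{lemma}
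\begin{proof}
Stop also at the first turn that begins with a property of Lemma~\ref{lem:scatter} violated. Let $\chi$ be the sum of $t^{|W|}$ over all directed paths $W$ present at the start of the last turn before stopping. Apply Lemma~\ref{lem:trails} with a slightly larger $t$, use \eqref{eq:absorb}, and sum over the $O(q)$ starting nodes. This gives $\chi\le q^{2-\lambda}(\ln n)^{O(1)}\le n^{1-\beta}$.

Consider the last turn that contributes to a cycle. Each hyperedge that it contributes has two old variables on the cycle. So the cycle consists of $m\ge1$ new collisions alternating with $m$ older paths, and each of these collisions contains a pair tested in this turn. A given tuple of paths can play this role in at most one turn. By \eqref{eq:pairs}, the expected total weight of cycles is at most $\sum_{m\ge1}(e^{2k}n^{-\beta})^m=O(n^{-\beta})$. Markov's inequality and Lemma~\ref{lem:scatter} finish the proof.
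\end{proof}

\subsection{Counting Leafless Subgraphs}

\begin{proof}[Proof of Lemma~\ref{lem:explore}]
Choose $\delta>0$ with $t:=\theta_3e^\delta<\vartheta$. Assume the conclusions of Lemmas~\ref{lem:size}, \ref{lem:scatter} and~\ref{lem:cycles}. The first two conditions of tameness then hold, and it remains to bound the sum.

Let $H$ be nonempty and leafless. Start with $H_0$ equal to a maximal family of node-disjoint cycles of $H$. While $H_0\ne H$, add a trail as follows.
\begin{enumerate}
\item If some node of $H_0$ has its parent edge in $H\setminus H_0$, add the maximal upward path in $H\setminus H_0$ from that node.
\item Otherwise, add a trail of $H\setminus H_0$ with both ends in $H_0$, in a light direction.
\end{enumerate}
In the second case such a trail exists, because the nodes outside $H_0$ have degree at least two and span no cycle. Neither direction of it ends with a down step, as the first case does not apply. In particular it contains a cross edge.

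A node of degree one in $H_0$ is the top of a maximal upward path. So every path added in the first case starts at a node of degree at least three in $H$, and these starting nodes are distinct. There are at most $2c(H)$ such nodes, since $H$ is leafless and its other edges form a forest. In total we add at most $3c(H)$ trails. All are light, and none ends with a down step.

Give a trail $W$ the weight $\omega(W)=\theta_3^{|W|}(\ln n)^{-4c(W)-1}$, and give a cycle $Q$ the weight $\theta_3^{|Q|}$. By \eqref{eq:absorb} for leafless subgraphs, $\theta_2^{|H|}$ is at most the product of the weights in the decomposition of $H$. By Lemma~\ref{lem:trails}, the admissible nonempty trails from any one node satisfy
\[
\sum_W\omega(W)e^{\delta|W|}=O(1/\ln n)\le\delta.
\]
Attach each trail to the cycle or trail in which its starting node first appeared. We claim that all systems of trails growing from one node, including the empty system, have total weight at most $e^\delta$. This follows by induction on the depth of the system: a trail $W$ brings at most $|W|$ new nodes, so the total is at most $\exp(\sum_W\omega(W)e^{\delta|W|})$. Consequently
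\[
\sum_H\theta_2^{|H|}\le\exp\Big(\sum_Q(\theta_3e^\delta)^{|Q|}\Big)-1\le n^{-\beta/4}.\qedhere
\]
\end{proof}

\section{The Likelihood Lemma}\label{sec:likelihood}

Reveal the labels one hyperedge at a time, in the order of exposure. The next hyperedge is known before its label, and the label is uniform given the past. We track the function $\Psi=\prod_{e\in X}\psi_e^y$ on $\Gamma^V$. Its mean is $\Psi^{=\emptyset}=\LR_X$.

\subsection{Transitions and Budgets}

When $e$ is exposed, $\Psi$ is multiplied by
\[
\psi^y_e=1+\sum_{T\subseteq e,\ |T|\ge2}(\psi^y_e)^{=T}.
\]
There are no terms with $|T|=1$, because the marginals of $\psi_e$ are uniform. Every term in the sum is bounded by a constant, and it has mean zero over the label $y_e$.

A \emph{transition from $U'$ to $U$ via $T$} consists of a set $U'$ of old variables, a set $T\subseteq e$ with $|T|\ge2$, and a set $U$ with $U'\triangle T\subseteq U\subseteq U'\cup T$. The component $\Psi^{=U}$ changes by
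\[
\xi_U=\sum\big(\Psi^{=U'}(\psi_e^y)^{=T}\big)^{=U},
\]
where the sum is over the transitions into $U$. At most $4^k$ transitions enter or leave any set.

A transition is a \emph{move} if $e$ is not a collision, $T=\{u,v\}$ with $u\in U'$, and $U=(U'\setminus\{u\})\cup\{v\}$. In that case $v$ is new, so $\Psi^{=U}$ was zero and no other transition enters $U$. Moreover $\xi_U=\E_{x_u}[\Psi^{=U'}(\psi_e^y)^{=T}]$, and the bound on maximal correlation gives
\begin{equation}\label{eq:move}
\|\xi_U\|_2\le\theta\|\Psi^{=U'}\|_2.
\end{equation}
If $e$ is not a collision, every other transition has $|U|>|U'|$.

Give a move the \emph{cost} $\theta_1^2$, and give every other transition the cost $(\ln n)^3$. We define \emph{budgets} $B(U)$. Initially $B(\emptyset)=1$ and all other budgets are zero. At each step, every transition from $U'$ to $U$ adds its cost times the previous value of $B(U')$ to $B(U)$. The budgets depend only on the sequence of exposed hyperedges.

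\begin{lemma}\label{lem:budget}
If $X$ is tame, then $B(\emptyset)\le1+n^{-\beta/4}$.
\end{lemma}
\begin{proof}
The budget $B(\emptyset)$ is a sum, over chains of transitions from $\emptyset$ to $\emptyset$ at distinct steps, of the product of the costs. A nonempty chain defines a subgraph $H$, consisting of the edges $(e,v)$ with $v\in T$ over its transitions. This subgraph is leafless, since a variable used only once would remain in the set.

Suppose the chain uses $m$ collisions. Each lowers the size of the set by at most $k$. Moves keep the size, and the remaining transitions raise it. So at most $(k+1)m$ transitions are not moves, and $m\le|H|/(\ln n)^{1/3}$ by tameness. Each move uses two edges, so the chain has cost at most $((1+o(1))\theta_1)^{|H|}$.

Given $H$, the chain is determined by the positions of the transitions that are not moves, together with $U\cap T$ for each of them. This leaves $(1+o(1))^{|H|}$ choices. Hence $B(\emptyset)\le1+\sum_H\theta_2^{|H|}$.
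\end{proof}

\subsection{The Potential}

\begin{proof}[Proof of Lemma~\ref{lem:likelihood}]
Let $h=\lceil\ln^2n\rceil$ and $\kappa=(\theta_1/\theta)^2>1$. Define
\[
\varrho(U)=\frac{\|\Psi^{=U}\|_2^2}{B(U)},\qquad\Phi=\sum_U\varrho(U)^h.
\]
If $B(U)=0$ then $\Psi^{=U}=0$, and we put $\varrho(U)=0$. Initially $\Phi=1$.

Consider one step, and take expectations over its label. We claim that
\[
\E\|\Psi^{=U}+\xi_U\|_2^{2h}\le\Big(B(U)\varrho(U)+\sum\mathrm{cost}\cdot B(U')\frac{\varrho(U')}{\kappa}\Big)^h,
\]
where the sum is over the transitions into $U$. For a move this is \eqref{eq:move}. Otherwise $\xi_U$ has mean zero and $\|\xi_U\|_2^2\le O(1)\sum\|\Psi^{=U'}\|_2^2$. The claim then follows from Proposition~\ref{prop:hyper}, because $h=o(\ln^3n)$.

The new budget of $U$ is $B(U)+\sum\mathrm{cost}\cdot B(U')$. Dividing by its $h$-th power and using convexity gives
\[
\E\,\varrho_{\mathrm{new}}(U)^h\le\varrho(U)^h+\kappa^{-h}\sum\varrho(U')^h.
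\]
Summing over $U$, we get $\E\,\Phi_{\mathrm{new}}\le(1+4^k\kappa^{-h})\Phi$.

Stop just before a step that would make $|X|>q$ or $B(\emptyset)>1+n^{-\beta/4}$. This decision does not depend on the next label. The factor $\kappa^{-h}$ is smaller than any power of $1/n$, so $\E\Phi\le2$ at the end of the stopped process. Its final likelihood ratio $\LR^*$ therefore satisfies
\[
\E(\LR^*)^2\le(1+n^{-\beta/4})\,\E\varrho(\emptyset)\le(1+n^{-\beta/4})\,2^{1/h}=1+o(1).
\]
The likelihood ratio is a martingale, so $\E\LR^*=1$, and hence $\E|\LR^*-1|=o(1)$. Budgets never decrease. By Lemma~\ref{lem:budget}, the process does not stop early when $X$ is tame, and then $\LR^*=\LR_X$.
\end{proof}

\end{document}
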